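\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{plain}

\newcommand{\EG}{{\sf EG}}
\newcommand{\Red}{{\sf Red}}
\newcommand{\dist}{{\sf dist}}
\newcommand{\Leb}{{\sf Leb}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\pagestyle{plain}
\title{The Edelman-Greene statistic, permutons, and dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{Edelman-Greene statistic} of a permutation $w\in S_n$ counts the Schur functions in its Stanley symmetric function. C.~Monical-B.~Pankow-A.~Yong proved that it is typically at least exponential in $n$. We show that its typical value is $e^{(\kappa+o(1))n^2}$ and that its expectation is $e^{(\kappa^*+o(1))n^2}$, for constants $0<\kappa<\kappa^*$. More generally, its logarithm divided by $n^2$ is asymptotically a continuous function of the \emph{permuton} of $w$. We prove analogous results for the number of reduced words and for the principal specialization of Schubert polynomials. The last of these answers R.~P.~Stanley's question of whether the largest such specialization has a limiting growth rate.
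\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

\subsection{Reduced word combinatorics}
Write $s_i$ for the transposition $(i,i+1)$ in the symmetric group $S_n$, and $\ell(w)$ for the number of inversions of $w\in S_n$. A word $(a_1,\ldots,a_{\ell(w)})$ with $w=s_{a_1}\cdots s_{a_{\ell(w)}}$ is a \emph{reduced word} for $w$. These words form the set $\Red(w)$. To count them, R.~P.~Stanley \cite{Stanley84} introduced a symmetric function $F_w$. By P.~Edelman-C.~Greene \cite{EG},
\begin{equation}\label{eqn:EG}
F_w=\sum_\lambda a_{w,\lambda}s_\lambda \text{ \ \ and \ \ } \#\Red(w)=\sum_\lambda a_{w,\lambda}f^\lambda.
\end{equation}
Here $s_\lambda$ is a Schur function, and
\begin{itemize}
\item $f^\lambda$ counts standard Young tableaux of shape $\lambda$; it equals $|\lambda|!$ divided by the product of the hook lengths of $\lambda$;
\item $a_{w,\lambda}$ counts \emph{EG tableaux}. These are the tableaux of shape $\lambda$ with strictly increasing rows and columns that spell a reduced word for $w$ when each row is read from right to left, starting with the top row.
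\end{itemize}
S.~Billey-B.~Pawlowski \cite{BP} defined the \emph{Edelman-Greene statistic}
\[\EG(w)=\sum_\lambda a_{w,\lambda},\]
the number of terms in (\ref{eqn:EG}).

Let $w\in S_n$ be uniformly random. B.~Pawlowski \cite[Theorem~3.2.7]{Pawlowski} proved that ${\mathbb E}[\EG]\geq 0.072\,(1.299)^n$. The main theorem of C.~Monical-B.~Pankow-A.~Yong \cite[Theorem~3.2]{MPY} says that for each $0<\gamma<\frac12$ there is $\alpha>0$ with
\[{\mathbb P}(\EG(w)\geq 2^{\alpha n})\geq 1-n^{-2\gamma} \text{ \ for large $n$.}\]
Later, G.~Orelowitz \cite{Orelowitz} maximized $\EG$ over permutations of a given Coxeter length. As far as we know, the two exponential bounds have remained the best ones for a random element of $S_n$. We show that the correct exponent is quadratic and that it has a leading coefficient. Logarithms are natural unless a base is shown.

\begin{theorem}[Typical and average growth]\label{thm:main}
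There are constants $0<\kappa<\kappa^*$ with the following properties.
\begin{itemize}
\item[(I)] For every $\eps>0$ there is $c>0$ such that, for $n$ sufficiently large,
\[{\mathbb P}\left(e^{(\kappa-\eps)n^2}\leq \EG(w)\leq e^{(\kappa+\eps)n^2}\right)\geq 1-e^{-cn}.\]
\item[(II)] Both ${\mathbb E}[\EG]$ and $\max_{w\in S_n}\EG(w)$ are $e^{(\kappa^*+o(1))n^2}$.
\item[(III)] $0.0009<\kappa\leq \frac18\log 2<0.0867$ and $0.0849<\kappa^*\leq \frac14\log 2<0.1733$.
\end{itemize}
\end{theorem}

The order of the failure probability in (I) is optimal; see Section~\ref{sec:remarks}. We do not obtain closed forms for $\kappa$ or $\kappa^*$.

\subsection{Complexity of transition}
The \emph{transition algorithm} of A.~Lascoux-M.-P.~Sch\"utzenberger \cite{LS} computes $\#\Red(w)$ by growing a tree ${\mathcal T}(w)$. This tree has exactly $\EG(w)$ leaves \cite[Lemma~3.1]{MPY}. Thus Theorem~\ref{thm:main} sharpens the run-time analysis of \cite{MPY}:

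\begin{corollary}
The number of leaves of ${\mathcal T}(w)$ is $e^{(\kappa+o(1))n^2}$ with high probability, and $e^{(\kappa^*+o(1))n^2}$ on average.
\end{corollary}

In contrast, the recurrence $\#\Red(w)=\sum_{w(i)>w(i+1)}\#\Red(ws_i)$ can be tabulated on all of $S_n$ in time $e^{O(n\log n)}$. Hence, on a typical input, traversing ${\mathcal T}(w)$ is far slower than tabulating every answer. This does not apply to implementations of transition that store repeated nodes.

\subsection{Permutons and Schubert polynomials}
Theorem~\ref{thm:main} comes from a statement about all permutations. A \emph{permuton} is a probability measure on $[0,1]^2$ with uniform marginals. Permutons form a compact space under weak convergence \cite{HKMRS}. The permuton $\mu_w$ of $w\in S_n$ has density $n$ on the squares $[\frac{i-1}{n},\frac in]\times[\frac{w(i)-1}{n},\frac{w(i)}{n}]$. Let $\Upsilon(w)={\mathfrak S}_w(1,\ldots,1)$ be the principal specialization of the Schubert polynomial.

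\begin{theorem}\label{thm:permuton}
There are continuous real functions ${\mathcal E},{\mathcal U},{\mathcal R}$ on the space of permutons such that, uniformly over $w\in S_n$ as $n\to\infty$,
\begin{align*}
\log\EG(w)&={\mathcal E}(\mu_w)\,n^2+o(n^2),\\
\log\Upsilon(w)&={\mathcal U}(\mu_w)\,n^2+o(n^2),\\
\log\#\Red(w)&=\ell(w)\log n+{\mathcal R}(\mu_w)\,n^2+o(n^2).
\end{align*}
\end{theorem}

R.~P.~Stanley \cite{Stanley17} asked whether $n^{-2}\log_2\max_{w\in S_n}\Upsilon(w)$ converges and, if so, to what. A.~Morales-I.~Pak-G.~Panova \cite{MPP} found the limit when $w$ is restricted to layered permutations. The general question is reported as open by D.~Anderson-G.~Panova-L.~Petrov \cite[Section~1.2]{APP}; see also \cite[Section~7.2]{MMY}. We answer its first part.

\begin{corollary}\label{cor:Stanley}
$\lim_{n\to\infty}n^{-2}\log\max_{w\in S_n}\Upsilon(w)$ exists, and equals $\max_\mu {\mathcal U}(\mu)$.
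\end{corollary}

\subsection{Dilation}
Both $\EG(w)$ and $\Upsilon(w)$ count reduced pipe dreams. Reducedness is a global condition, so it is destroyed by cutting and pasting. However, by a theorem of A.~Knutson-E.~Miller \cite{KM}, it amounts to an upper bound on the number of cells together with upper bounds on certain last passage times. In Section~\ref{sec:2} we show that relaxing these bounds slightly has little effect on the count. For $\EG$, this uses the noncommutative Schur functions of S.~Fomin-C.~Greene \cite{FG}.

In Section~\ref{sec:3} we cut pipe dreams into tiles and replace each tile by a $k\times k$ array of independently chosen tiles. This compares the counts at two scales and forces convergence. The scheme is borrowed from R.~Basu-S.~Ganguly-A.~Sly \cite{BGS}, who used it to establish the upper tail rate function in first passage percolation. It is also related to the tile-by-tile counting of H.~Cohn-R.~Kenyon-J.~Propp \cite{CKP}. No result of those two papers is needed here. Section~\ref{sec:4} deduces Theorem~\ref{thm:main}.

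\section{Pipe dreams}\label{sec:2}

\subsection{Preliminaries}
Let $[n]=\{1,\ldots,n\}$. The \emph{rank function} of $w\in S_n$ is
\[r_w(p,q)=\#\{i\leq p: w(i)\leq q\}.\]
For $v,w\in S_n$, the Bruhat relation $v\leq w$ is equivalent to $r_v\geq r_w$. We write $u\times v$ for the block diagonal sum of permutations, and $1^m$ for the identity of $S_m$.

For a permuton $\mu$, put $\mu(x,y)=\mu([0,x]\times[0,y])$. This function is $1$-Lipschitz in each variable, and $\mu_w(p/n,q/n)=r_w(p,q)/n$. Weak convergence is given by the metric $\dist(\mu,\nu)=\sup|\mu(x,y)-\nu(x,y)|$. For $w_j\in S_{n_j}$, the notation $w_j\to\mu$ means that $n_j\to\infty$ and $\dist(\mu_{w_j},\mu)\to 0$. We use two facts from \cite{HKMRS}. Every permuton is the limit of a sequence $w_n\in S_n$ ($n=1,2,\ldots$). If $w_j\to\mu$, then $\ell(w_j)/n_j^2$ tends to a number $\ell(\mu)$ depending only on $\mu$.

We use matrix coordinates, so the first coordinate increases to the south and the second to the east. For $i,y\geq1$, the \emph{cell} $(i,y)$ is the unit square $[i-1,i]\times[y-1,y]$. A \emph{pipe dream} is a finite set $P$ of cells. Its \emph{word} is obtained by reading each row from right to left, starting with the top row, and recording $i+y-1$ for each $(i,y)\in P$. If this word lies in $\Red(w)$, then $P$ is a \emph{reduced pipe dream for $w$}. For $w\in S_n$ these lie in $[n]^2$, and there are $\Upsilon(w)$ of them \cite{BB,BJS}. We also need I.~G.~Macdonald's identity \cite[(6.11)]{MacSchubert}:
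\begin{equation}\label{eqn:Macdonald}
\Upsilon(w)=\frac{1}{\ell(w)!}\sum_{a\in\Red(w)}a_1a_2\cdots a_{\ell(w)}.
\end{equation}

A \emph{rectangle} is a set $R=[a,a']\times[b,b']$ with integer corners; it may be degenerate. An \emph{antidiagonal} is a sequence of cells, each strictly north and strictly east of the one before. Let $A_P(R)$ be the largest size of an antidiagonal in $R$ that uses no cell of $P$. Abbreviate $A_P(p,q)=A_P([0,p]\times[0,q])$.

The initial ideal in \cite[Theorem~B]{KM} is described there both by its antidiagonal generators and by its minimal primes. Equating the two descriptions gives:

\begin{theorem}[A.~Knutson-E.~Miller \cite{KM}]\label{thm:KM}
Let $w\in S_n$ and $P\subseteq[n]^2$. Then $P$ contains a reduced pipe dream for $w$ if and only if $A_P(p,q)\leq r_w(p,q)$ for all $p,q\in[n]$.
\end{theorem}

\subsection{Description of $\EG(w)$}
For $i\geq 1$ and $y\geq 0$ let
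\[M_P(i,y)=\#\{y'\leq y:(i,y')\in P\},\]
and set $M_P(0,y)=y$. Call $P$ \emph{Yamanouchi} if $M_P(i,y)\geq M_P(i+1,y)$ for all $i,y$.

Let $y_{i,1}<y_{i,2}<\cdots$ be the columns of the cells of $P$ in row $i$, and put $T_P(i,j)=i+y_{i,j}-1$. Then $P$ is Yamanouchi exactly when its row sizes weakly decrease and $y_{i,j}\leq y_{i+1,j}$ wherever both are defined. Equivalently, $T_P$ is a tableau with strictly increasing rows and columns. Every such tableau of positive integers arises from a unique $P$, and the reading word of $T_P$ is the word of $P$. Therefore
\[\EG(w)=\#\{\text{Yamanouchi reduced pipe dreams for $w$}\}.\]

\begin{example}
The reduced pipe dreams for $w=2143$ are $\{(1,1),(1,3)\}$, $\{(1,1),(2,2)\}$ and $\{(1,1),(3,1)\}$. Only the first two are Yamanouchi. So $\Upsilon(w)=3$ and $\EG(w)=2$.\qed
\end{example}

We treat the two statistics together. Let $Z$ be either $\EG$ or $\Upsilon$. If $Z=\EG$, \emph{admissible} means Yamanouchi. If $Z=\Upsilon$, every pipe dream is admissible. In both cases $Z(w)$ counts the admissible reduced pipe dreams for $w$.

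\subsection{Nearly reduced pipe dreams}
We use the elementary estimate
\begin{equation}\label{eqn:binom}
\sum_{0\leq j\leq d}\binom{N}{j}\leq (3N/d)^d \qquad (0<d\leq N).
\end{equation}

\begin{proposition}\label{prop:removal}
Let $v\in S_n$ and $0<d\leq 3n^2$. The number of admissible $P\subseteq[n]^2$ that contain a reduced pipe dream for $v$ and satisfy $\#P\leq\ell(v)+d$ is at most
\[4^n(9n^2/d)^d\,Z(v).\]
\end{proposition}
\begin{proof}
For $Z=\Upsilon$, choose the reduced pipe dream and at most $d$ further cells, and apply (\ref{eqn:binom}). This fails for $Z=\EG$, since a subset of a Yamanouchi pipe dream need not be Yamanouchi. We argue algebraically instead.

Let $m=2n-1$, and let $z=(z_1,\ldots,z_m)$ be elements of a ring. For a partition $\nu$, define $s_\nu(z)=\sum_S z_{b_1}z_{b_2}\cdots$. The sum is over semistandard tableaux $S$ of shape $\nu$ with entries in $[m]$, and $b_1b_2\cdots$ is the \emph{column word} of $S$, read up each column, from left to right. Put $e_k(z)=s_{(1^k)}(z)$. Suppose that
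\begin{equation}\label{eqn:FG}
z_iz_j=z_jz_i \ \ (|i-j|\geq2), \qquad (z_i+z_{i+1})z_{i+1}z_i=z_{i+1}z_i(z_i+z_{i+1}).
\end{equation}
Then by \cite[Theorem~1.1]{FG} the $e_k(z)$ commute, and the homomorphism $e_k(x)\mapsto e_k(z)$ from the ring of symmetric polynomials in $x_1,\ldots,x_m$ sends $s_\nu(x)$ to $s_\nu(z)$.

Let $u=(u_1,\ldots,u_m)$ be the generators of the nil-Coxeter algebra of $S_{2n}$. This algebra has a basis $\{u_w\}$, and a product $u_{b_1}u_{b_2}\cdots$ equals $u_w$ if $b\in\Red(w)$ and is $0$ if $b$ is not reduced. The $u_i$ satisfy (\ref{eqn:FG}). So do the elements $1+u_i$, because
\[(1+u_{i+1})(1+u_i)=1+(u_i+u_{i+1})+u_{i+1}u_i\]
commutes with $u_i+u_{i+1}$. Moreover $e_k(1+u)=\sum_j\binom{m-j}{k-j}e_j(u)$, exactly as for commuting variables. Hence the expansion
\begin{equation}\label{eqn:shift}
s_\nu(1+x_1,\ldots,1+x_m)=\sum_\rho\gamma_{\nu,\rho}\,s_\rho(x_1,\ldots,x_m)
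\end{equation}
stays valid when $x$ is replaced by $u$.

The coefficients $\gamma_{\nu,\rho}$ are classical \cite[I.3, Example~10]{MacBook}, and we need only a bound on them. Let $\nu$ fit in the $n\times n$ square and put $\alpha_i=\nu_i+m-i$. Then $\sum\alpha_i\leq 3n^2$. The Vandermonde product is translation invariant, so the left side of (\ref{eqn:shift}) equals
\[\frac{\det\big((1+x_j)^{\alpha_i}\big)}{\prod_{i<j}(x_i-x_j)}=\sum_{\beta}\prod_{i=1}^m\binom{\alpha_i}{\beta_i}\frac{\det\big(x_j^{\beta_i}\big)}{\prod_{i<j}(x_i-x_j)}.\]
Each quotient on the right is $0$, or is $\pm s_\rho$ with $|\nu|-|\rho|=\sum(\alpha_i-\beta_i)$. Thus
\begin{equation}\label{eqn:gamma}
|\gamma_{\nu,\rho}|\leq\binom{3n^2}{|\nu|-|\rho|}.
\end{equation}

Now compare coefficients of $u_v$. In $s_\rho(u)$, the coefficient counts semistandard tableaux of shape $\rho$ whose column word lies in $\Red(v)$. This number is $a_{v,\rho'}$, where $\rho'$ is the conjugate shape (\cite{EG}; see \cite[Section~1]{BP} for this form). In $s_\nu(1+u)$, the coefficient counts pairs consisting of a semistandard tableau of shape $\nu$ and a subword of its column word that lies in $\Red(v)$.

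If $P$ is as in the statement, the transpose of $T_P$ is semistandard, has entries in $[m]$, and fits in the $n\times n$ square. Its column word is the word of $P$, which has a subword in $\Red(v)$. By (\ref{eqn:shift}) and (\ref{eqn:gamma}), the number of $P$ giving a fixed shape $\nu$ is at most
\[\sum_\rho\gamma_{\nu,\rho}\,a_{v,\rho'}\leq\binom{3n^2}{|\nu|-\ell(v)}\EG(v).\]
There are at most $4^n$ shapes $\nu$, and $0\leq|\nu|-\ell(v)\leq d$. Apply (\ref{eqn:binom}).
\end{proof}

\begin{lemma}\label{lemma:shift}
If $v\in S_n$ and $m\geq0$, then $Z(1^m\times v)\leq\binom{n+m}{m}^nZ(v)$.
\end{lemma}
\begin{proof}
The reduced words for $1^m\times v$ come from those for $v$ by adding $m$ to each letter. Hence $\EG(1^m\times v)=\EG(v)$.

For $\Upsilon$, we first show that a reduced word for $v$ has at most $nk$ letters that are at most $k$. (This is the bound of N.~Alon-E.~Gy\H{o}ri \cite{AG} for allowable sequences.) Apply the letters in order to $12\cdots n$. A letter $a$ moves some value $c$ from position $a+1$ to position $a$, past a smaller value; charge that letter to $c$. The number of smaller values to the left of $c$ never increases, and it drops by one with each charge to $c$. Just before a letter $a\leq k$ is charged to $c$, this number lies in $[k]$. So at most $k$ such letters are charged to $c$, which proves the bound.

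It follows that the $t$-th smallest letter of any $a\in\Red(v)$ is at least $\lceil t/n\rceil$. Therefore
\[\prod_t\frac{a_t+m}{a_t}\leq\prod_{k=1}^n\Big(1+\frac mk\Big)^n=\binom{n+m}{m}^n.\]
Now use (\ref{eqn:Macdonald}).
\end{proof}

For $v\in S_n$, let $Z_\eps(v)$ be the number of admissible $P\subseteq[n]^2$ such that
\[\#P\leq\ell(v)+\eps n^2 \text{ \ \ and \ \ } A_P(p,q)\leq r_v(p,q)+\eps n \text{ \ for all $p,q\in[n]$.}\]

\begin{proposition}\label{prop:robust}
If $v\in S_n$ and $0<\eps\leq\frac12$, then $Z_\eps(v)\leq 16^n(9/\eps)^{5\eps n^2}Z(v)$.
\end{proposition}
\begin{proof}
Let $m=\lfloor\eps n\rfloor$, and let $P$ be counted by $Z_\eps(v)$. Define $P^+\subseteq[n+m]^2$ by translating $P$ by $(m,m)$ and filling the first $m$ rows and the first $m$ columns. Then $P^+$ is admissible, it determines $P$, and $\#P^+\leq\ell(v)+4\eps n^2$.

If $\min(p,q)\leq m$, then $A_{P^+}(p,q)=0$. Otherwise
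\[A_{P^+}(p,q)=A_P(p-m,q-m)\leq r_v(p-m,q-m)+m=r_{1^m\times v}(p,q).\]
By Theorem~\ref{thm:KM}, $P^+$ contains a reduced pipe dream for $1^m\times v$. Since $n+m\leq2n$, Proposition~\ref{prop:removal} gives
\[Z_\eps(v)\leq16^n(9/\eps)^{4\eps n^2}Z(1^m\times v).\]
Finally, apply Lemma~\ref{lemma:shift}, noting that $\binom{n+m}{m}\leq(6/\eps)^{\eps n}$ by (\ref{eqn:binom}).
\end{proof}

\section{Proof of Theorem~\ref{thm:permuton} and Corollary~\ref{cor:Stanley}}\label{sec:3}

\subsection{Comparing two scales}
The main step is the following inequality.

\begin{proposition}\label{prop:dilation}
Suppose $w_j\in S_{n_j}$ and $v_j\in S_{N_j}$ converge to the same permuton $\mu$. Then
\[\liminf_{j\to\infty}\frac{\log Z(v_j)}{N_j^2}\geq\limsup_{j\to\infty}\frac{\log Z(w_j)}{n_j^2}.\]
\end{proposition}

\noindent\emph{Proof of Proposition~\ref{prop:dilation}:}
Let $\Lambda\leq\log 2$ be the right side. We may assume $\Lambda>0$. Appending $o(n_j)$ fixed points to $w_j$ changes none of $Z(w_j)$, $\mu$ and $\Lambda$. So we may also assume that each positive integer divides $n_j$ for all large $j$. Fix a large integer $K$ and put $\eps=1/K$. All constants implied by $O(\cdot)$ in this proof are absolute.

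Call a function of two variables \emph{monotone} if it weakly decreases in the first and weakly increases in the second. Suppose $K$ divides $n$, and let $P\subseteq[n]^2$ be admissible. We attach to $P$ monotone functions $h^0_P,\ldots,h^K_P:\{0,\ldots,n\}^2\to[0,n]$. Let $h_P^0=M_P$ if $Z=\EG$, and $h^0_P=0$ if $Z=\Upsilon$. For $t\in[K]$ put $p_t=tn/K$ and
\[h^t_P(a,b)=\begin{cases}A_P([a,p_t]\times[0,b])&\text{if $a\leq p_t$,}\\ 0&\text{otherwise.}\end{cases}\]

For a function $F$ and a rectangle $R=[a,a']\times[b,b']$, define
\[\nabla F(R)=F(a,b')-F(a',b).\]
This is the value at the northeast corner minus the value at the southwest corner. An antidiagonal in $[a',p_t]\times[0,b]$ can be followed by any antidiagonal in $R$. Hence
\begin{equation}\label{eqn:dual}
A_P(R)\leq\nabla h^t_P(R)\text{ \ whenever $t\in[K]$ and $a'\leq p_t$.}
\end{equation}

\begin{claim}\label{claim:flat}
There are $w=w_j$, $n=n_j$, a multiple $J$ of $K$, and a set ${\mathcal F}$ of admissible reduced pipe dreams for $w$, such that $L=n/J$ and $E=\eps L$ are positive integers and the following hold. Here a \emph{tile} is one of the $J^2$ closed $L\times L$ squares into which $[0,n]^2$ divides.
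\begin{itemize}
\item[(a)] $\dist(\mu_w,\mu)\leq\eps$, \ $\ell(w)\leq(\ell(\mu)+\eps)n^2$, \ and \ $\log\#{\mathcal F}\geq(\Lambda-\eps)n^2$.
\item[(b)] For each tile $\tau$, the number $\#(P\cap\tau)$ is the same for all $P\in{\mathcal F}$.
\item[(c)] All but at most $\eps J^2$ tiles $\tau$ are \emph{flat}. This means that there are affine functions $g^0_\tau,\ldots,g^K_\tau$, each varying by at most $E$ on a cell, such that $|h^t_P-g^t_\tau|\leq3E$ at the lattice points of $\tau$, for all $t$ and all $P\in{\mathcal F}$.
\end{itemize}
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:flat}:}
Let ${\mathcal X}$ be the set of $(K+1)$-tuples of monotone functions $[0,1]^2\to[0,1]$, with the topology of pointwise convergence. By Tychonoff's theorem, ${\mathcal X}$ is compact. An admissible $P\subseteq[n]^2$ gives a point $f_P\in{\mathcal X}$, where $f^t_P(x,y)=h^t_P(\lfloor nx\rfloor,\lfloor ny\rfloor)/n$.

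For open $U\subseteq{\mathcal X}$, let ${\mathcal F}_j(U)$ be the set of admissible reduced pipe dreams $P$ for $w_j$ with $f_P\in U$. There is $f\in{\mathcal X}$ such that
\begin{equation}\label{eqn:heavy}
\limsup_{j\to\infty} n_j^{-2}\log\#{\mathcal F}_j(U)=\Lambda\text{ \ for every neighborhood $U$ of $f$.}
\end{equation}
Otherwise ${\mathcal X}$ is covered by finitely many open sets for which the left side is less than $\Lambda$, and this contradicts the definition of $\Lambda$.

A function of several real variables that is monotone in each is Fr\'echet differentiable almost everywhere \cite{CC}. Divide $[0,1]^2$ into closed squares of side $1/J$. Call such a square \emph{good} if, on it, each $f^t$ is within $\eps/J$ of an affine function. A point at which all the $f^t$ are differentiable lies only in good squares once $J$ is large. By dominated convergence, the area of the other squares tends to $0$. Fix a multiple $J$ of $K$ for which at most $\eps J^2$ squares are not good, and fix the affine functions on the good squares.

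Choose an integer $Q$ so that each of these affine functions varies by at most $\eps/J$ on a square of side $1/(JQ)$. Let $U$ consist of the tuples that differ from $f$ by less than $\eps/J$ at every vertex of the grid of mesh $1/(JQ)$. On a square of this grid, a monotone function lies between its values at two corners. So on each good square, every component of a tuple in $U$ is within $3\eps/J$ of the corresponding affine function. Rescaling by $n=n_j\geq JQ$ gives (c) for all $P\in{\mathcal F}_j(U)$.

Finally, sort ${\mathcal F}_j(U)$ by the numbers $\#(P\cap\tau)$. There are at most $(n^2+1)^{J^2}=e^{o(n^2)}$ classes. Let ${\mathcal F}$ be a largest class. Then (b) holds, and by (\ref{eqn:heavy}) so does (a) for a suitable large $j$.\qed

\smallskip
Fix these data, and fix $P_0\in{\mathcal F}$. Let $k\geq1$. Form $X_0\subseteq[kn]^2$ by replacing each cell of $P_0$ with a $k\times k$ block of cells. Define $h^t_{X_0}$ as above, with $kn$ in place of $n$. Then $X_0$ is admissible, and
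\begin{equation}\label{eqn:blowup}
h^t_{X_0}(kz)=k\,h^t_{P_0}(z)\text{ \ for all lattice points $z\in[0,n]^2$ and all $t$.}
\end{equation}
Indeed, $M_{X_0}(i,y)$ is $k$ times the linear interpolation of $M_{P_0}(\lceil i/k\rceil,\cdot)$ at $y/k$. This gives admissibility and the case $t=0$. For $t\geq1$ we need $A_{X_0}(kR)=kA_{P_0}(R)$. The inequality ``$\geq$'' follows by using the antidiagonal of each block. For ``$\leq$'', note that the cells numbered $1,k+1,2k+1,\ldots$ in an antidiagonal lie in blocks that again form an antidiagonal.

For a flat tile $\tau$, let $G^t_\tau(z)=k\,g^t_\tau(z/k)$. This affine function has the same linear part as $g^t_\tau$. By (\ref{eqn:blowup}), monotonicity and (c),
\begin{equation}\label{eqn:close}
|h^t_{X_0}-G^t_\tau|\leq4kE\text{ \ at the lattice points of $k\tau$.}
\end{equation}

Divide $[0,kn]^2$ into closed $L\times L$ squares, called \emph{patches}. Each region $k\tau$ consists of $k^2$ patches. A \emph{dilation} is a pipe dream $X\subseteq[kn]^2$ built as follows.
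\begin{itemize}
\item If $\tau$ is not flat, $X$ agrees with $X_0$ on $k\tau$.
\item If $\tau$ is flat, each patch of $k\tau$ is filled with a translate of $P\cap\tau$ for some $P\in{\mathcal F}$. Different patches may use different $P$.
\end{itemize}
By (b), every dilation has exactly $k^2\ell(w)$ cells. Let ${\mathcal F}_\tau=\{P\cap\tau:P\in{\mathcal F}\}$. The tiles that are not flat contain at most $\eps n^2$ cells in total, so $\#{\mathcal F}\leq2^{\eps n^2}\prod_{\tau\text{ flat}}\#{\mathcal F}_\tau$. The number of dilations is therefore
\begin{equation}\label{eqn:count}
\prod_{\tau\text{ flat}}(\#{\mathcal F}_\tau)^{k^2}\geq e^{(\Lambda-2\eps)k^2n^2}.
\end{equation}

\begin{claim}\label{claim:anti}
If $X$ is a dilation and $p,q\in[kn]$, then
\[A_X(p,q)\leq kn\,\mu\Big(\frac{p}{kn},\frac{q}{kn}\Big)+43\eps kn.\]
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:anti}:}
We begin with a general observation. Suppose a rectangle $R$ is cut into closed blocks by fewer than $s$ horizontal and fewer than $s$ vertical lattice lines. Suppose also that $\eta\geq0$ and $A_X(R')\leq\nabla F(R')+\eta$ for every rectangle $R'$ inside a single block. Then
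\begin{equation}\label{eqn:telescope}
A_X(R)\leq\nabla F(R)+2s\eta.
\end{equation}
To see this, take an antidiagonal in $R$. Draw a path from the southwest corner of $R$ to the northeast corner, using unit steps north, east and northeast, that crosses each cell of the antidiagonal diagonally. Break the path where it first meets each cutting line. There are at most $2s$ pieces, and each spans a rectangle $R'$ inside one block. These rectangles cover the antidiagonal, and the numbers $\nabla F(R')$ telescope to $\nabla F(R)$. This proves (\ref{eqn:telescope}).

Fix $t\in[K]$. Since $K$ divides $J$, the region $[0,p_t]\times[0,n]$ is a union of tiles. Let $\tau$ be one of them. We show that
\begin{equation}\label{eqn:macro}
A_X(R)\leq\nabla h^t_{X_0}(R)+20kE\text{ \ for every rectangle $R\subseteq k\tau$.}
\end{equation}
If $\tau$ is not flat, this follows from (\ref{eqn:dual}) applied to $X_0$.

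Suppose $\tau$ is flat. Let $R'$ lie in a patch of $k\tau$ that was filled using $P\in{\mathcal F}$, and let $R''\subseteq\tau$ be the corresponding translate of $R'$. By (\ref{eqn:dual}) and (c),
\[A_X(R')=A_P(R'')\leq\nabla h^t_P(R'')\leq\nabla g^t_\tau(R'')+6E=\nabla G^t_\tau(R')+6E.\]
Now (\ref{eqn:telescope}) with $s=k$ gives $A_X(R)\leq\nabla G^t_\tau(R)+12kE$. Together with (\ref{eqn:close}), this proves (\ref{eqn:macro}).

Apply (\ref{eqn:telescope}) again, this time to $[0,kp_t]\times[0,kq']$ with $q'\in[n]$, cut along the regions $k\tau$, and with $s=J$. Using (\ref{eqn:macro}), (\ref{eqn:blowup}) and Theorem~\ref{thm:KM},
\[A_X(kp_t,kq')\leq kA_{P_0}(p_t,q')+40kEJ\leq k\,r_w(p_t,q')+40\eps kn.\]
Any $(p,q)$ can be rounded up to some $(kp_t,kq')$ by adding at most $\eps kn$ to each coordinate. The claim follows from (a) and the Lipschitz property of $\mu$.\qed

\smallskip
A dilation need not be Yamanouchi. We repair this by adding a few columns.

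\begin{claim}\label{claim:repair}
Each dilation $X$ can be made into an admissible pipe dream $Y$ by inserting at most $88\eps kn$ columns, with cells only in the first $kn$ rows. The positions of the new columns do not depend on $X$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:repair}:}
If $Z=\Upsilon$, take $Y=X$. Suppose $Z=\EG$. For $a,b\in[kJ]$, we define an integer valued function $M_{a,b}$ on the lattice points of the patch
\[[(a-1)L,aL]\times[(b-1)L,bL]\subseteq k\tau.\]
If $\tau$ is not flat, $M_{a,b}$ is the restriction of $M_{X_0}$. If $\tau$ is flat and the patch was filled using $P$, then $M_{a,b}$ is the translate of $M_P|_\tau$ plus an integer constant. By (c), the constant can be chosen so that $|M_{a,b}-G^0_\tau|\leq3E+1\leq4E$.

In both cases $M_{a,b}$ is monotone. For each cell $(i,y)$ of the patch, the difference $M_{a,b}(i,y)-M_{a,b}(i,y-1)$ is $1$ if $(i,y)\in X$, and is $0$ otherwise. By (\ref{eqn:close}),
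\begin{equation}\label{eqn:global}
|M_{a,b}-M_{X_0}|\leq8kE.
\end{equation}

For $1\leq c<kJ$, let $\Delta_c=16kE$ if $k$ divides $c$, and let $\Delta_c=8E$ otherwise. On the side their patches share, $M_{a,b}$ and $M_{a+1,b}$ differ by at most $\Delta_a$. Likewise $M_{a,b}$ and $M_{a,b+1}$ differ by at most $\Delta_b$. Put $D_c=\Delta_1+\cdots+\Delta_{c-1}$, so that
\[0\leq D_c\leq8E\cdot kJ+16kE\cdot J=24\eps kn\qquad(c\in[kJ]).\]
For $b\in[kJ]$, $i\in[kn]$ and $(b-1)L\leq y\leq bL$, define
\[H_b(i,y)=M_{a,b}(i,y)-D_a+D_b,\text{ \ where $a=\lceil i/L\rceil$.}\]
Then $H_b$ weakly decreases in $i$. This is clear within a patch, and between patches it holds because
\[M_{a+1,b}(aL+1,y)\leq M_{a+1,b}(aL,y)\leq M_{a,b}(aL,y)+\Delta_a.\]

It remains to join the functions $H_b$. For $0\leq b<kJ$ let $\psi_b(i)=H_{b+1}(i,bL)$. For $1\leq b<kJ$ let $\phi_b(i)=H_b(i,bL)$. Let $\phi_0$ be the constant $-32\eps kn$, and put $\Delta_0=20\eps kn$. All the $\phi_b$ and $\psi_b$ weakly decrease in $i$, and
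\[0\leq\psi_b-\phi_b\leq2\Delta_b.\]
For $b\geq1$ this follows from the bound on shared sides. For $b=0$ it follows from (\ref{eqn:global}) and $M_{X_0}(i,0)=0$.

Insert $2\Delta_b$ new columns along the line $y=bL$, for each $0\leq b<kJ$. In the $s$-th of them, place a cell in row $i\in[kn]$ exactly when $s\leq\psi_b(i)-\phi_b(i)$. Call the result $Y$. For $i\in[kn]$, the function $M_Y+\phi_0$ is given by the $H_b$ on the old columns and by $\min(\phi_b(i)+s,\psi_b(i))$ on the new ones. Both weakly decrease in $i$, and the rows below row $kn$ are empty. Hence $Y$ is Yamanouchi. The number of new columns is at most $40\eps kn+48\eps kn$.\qed

\smallskip
We can now finish. Keep $w$, $n$ and ${\mathcal F}$ fixed. Let $v=v_j$ and $N=N_j$, where $j$ is large, and choose
\[k=\left\lfloor\frac{N}{(1+88\eps)n}\right\rfloor,\text{ \ so that \ }kn\geq(1-89\eps)N.\]
Claim~\ref{claim:repair} gives an injection $X\mapsto Y$ from dilations to admissible subsets of $[N]^2$. By (a) and $v_j\to\mu$,
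\[\#Y\leq k^2\ell(w)+88\eps N^2\leq\ell(v)+O(\eps N^2).\]
The cells of $[N]^2$ that do not come from $[kn]^2$ lie in $N-kn$ rows and $N-kn$ columns. An antidiagonal meets each of these at most once. The remaining cells have only moved east. So for $p,q\in[N]$, Claim~\ref{claim:anti} gives
\begin{align*}
A_Y(p,q)&\leq A_X(\min(p,kn),\min(q,kn))+2(N-kn)\\
&\leq N\mu(p/N,q/N)+O(\eps N)\\
&\leq r_v(p,q)+O(\eps N).
\end{align*}
Thus every $Y$ is counted by $Z_{C\eps}(v)$, for an absolute constant $C$. For $K$ large, (\ref{eqn:count}) and Proposition~\ref{prop:robust} yield
\[\liminf_{j\to\infty}\frac{\log Z(v_j)}{N_j^2}\geq(1-89\eps)^2(\Lambda-2\eps)-5C\eps\log\frac{9}{C\eps}.\]
Let $K\to\infty$.\qed

\subsection{Conclusion of the proofs}

\noindent\emph{Proof of Theorem~\ref{thm:permuton}:}
For $w\in S_n$, let $\Phi(w)$ be one of
\[\frac{\log\EG(w)}{n^2},\qquad\frac{\log\Upsilon(w)}{n^2},\qquad\frac{\log\#\Red(w)-\ell(w)\log n}{n^2}.\]
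We first show that $\Phi(w_j)$ converges whenever $w_j\to\mu$. In the first two cases, this is Proposition~\ref{prop:dilation} with $v_j=w_j$.

In the third case, write $n=n_j$ and $\ell=\ell(w_j)$, and set
\[\theta_j=\frac1{n^2}\log\frac{n^\ell\,\#\Red(w_j)}{\ell!}.\]
Fix a positive integer $c$. The letters of a reduced word for $1^{cn}\times w_j$ lie between $cn$ and $(c+1)n$. So (\ref{eqn:Macdonald}) gives
\[\theta_j\leq\frac{\log\Upsilon(1^{cn}\times w_j)-\ell\log c}{n^2}\leq\theta_j+\frac1c.\]
The permutations $1^{cn}\times w_j$ converge to a permuton, so the middle term converges. Since $c$ is arbitrary, $\theta_j$ converges. By Stirling's formula,
\[\Phi(w_j)-\theta_j=n^{-2}\log(\ell!/n^{2\ell})\longrightarrow\ell(\mu)\log\ell(\mu)-\ell(\mu),\]
where $0\log0=0$. Hence $\Phi(w_j)$ converges.

In each case, interleaving two sequences shows that the limit depends only on $\mu$. Call it $\overline\Phi(\mu)$. Suppose $\mu_i\to\mu$. Choose permutations $w_i$ of size at least $i$ with $\dist(\mu_{w_i},\mu_i)\leq1/i$ and $|\Phi(w_i)-\overline\Phi(\mu_i)|\leq1/i$. Then $w_i\to\mu$, so $\overline\Phi(\mu_i)\to\overline\Phi(\mu)$. Thus $\overline\Phi$ is continuous.

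Finally, $\max_{w\in S_n}|\Phi(w)-\overline\Phi(\mu_w)|\to0$. If not, compactness gives a sequence $w_j\to\mu$ along which this difference stays away from $0$, although both of its terms tend to $\overline\Phi(\mu)$.\qed

\medskip
\noindent\emph{Proof of Corollary~\ref{cor:Stanley}:}
The continuous function ${\mathcal U}$ attains its maximum, and the maximizer is the limit of a sequence $w_n\in S_n$. Hence $\max_{w\in S_n}{\mathcal U}(\mu_w)\to\max_\mu{\mathcal U}(\mu)$. Apply Theorem~\ref{thm:permuton}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:4}

\subsection{The typical and the average value}
Let $\Leb$ be Lebesgue measure on $[0,1]^2$, and define
\[\kappa={\mathcal E}(\Leb),\qquad\kappa^*=\max_\mu{\mathcal E}(\mu).\]

Given $\eps>0$, Theorem~\ref{thm:permuton} provides $\eta>0$ such that, for large $n$, the inequality $\dist(\mu_w,\Leb)\leq2\eta$ implies $|\log\EG(w)-\kappa n^2|\leq\eps n^2$. For uniform $w$, the variable $r_w(p,q)$ is hypergeometric with mean $pq/n$. By W.~Hoeffding's inequality \cite{Hoeffding},
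\[{\mathbb P}\big(|r_w(p,q)-pq/n|\geq\eta n\big)\leq2e^{-2\eta^2n}.\]
A union bound over $p,q\in[n]$ proves (I).

The statement about the maximum in (II) is proved exactly as Corollary~\ref{cor:Stanley}. The statement about the mean follows, because $\max\EG/n!\leq{\mathbb E}[\EG]\leq\max\EG$.

\subsection{Bounds on the constants}
The \emph{Lehmer code} of $u$ has entries $c_i=\#\{j>i:u(j)<u(i)\}$. Let $\lambda(u)$ be the partition obtained by sorting them. Then $a_{u,\lambda(u)}=1$ \cite[Theorem~4.1]{Stanley84}.

\begin{lemma}\label{lemma:lower}
Suppose $w$ contains $u=u_1\times\cdots\times u_m$ as a pattern. Let $\ell=\ell(u)$, and let $\Pi$ be the product of all hook lengths of $\lambda(u_1),\ldots,\lambda(u_m)$. Then $\EG(w)\geq\sqrt{\ell!}/\Pi$.
\end{lemma}
\begin{proof}
Reduced words for $u$ are shuffles of reduced words for the blocks. So
\[\#\Red(u)=\ell!\prod_i\frac{\#\Red(u_i)}{\ell(u_i)!}\geq\ell!\prod_i\frac{f^{\lambda(u_i)}}{\ell(u_i)!}=\frac{\ell!}{\Pi}.\]
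Since $\sum_{|\lambda|=\ell}(f^\lambda)^2=\ell!$, equation (\ref{eqn:EG}) gives $\#\Red(u)\leq\EG(u)\sqrt{\ell!}$. Finally, $\EG$ is monotone under pattern containment \cite[Theorem~1.1]{BP}.
\end{proof}

\begin{proposition}\label{prop:lower}
$\kappa\geq\frac1{256}\left(\log\frac{27}{13}-\frac12\right)$ and $\kappa^*\geq\frac16+\frac1{12}\log\frac38$.
\end{proposition}
\begin{proof}
Let $u\in S_b$ be uniform. The entries $c_i$ of its code are independent, with $c_i$ uniform on $\{0,\ldots,b-i\}$. The hook lengths of $\lambda(u)$ have sum
\[\sum_i\binom{c_i+1}{2}+\sum_{i<j}\min(c_i,c_j).\]
The mean of this sum is asymptotic to $b^3$ times
\[\int_0^1\frac{t^2}{6}\,dt+\int_0^1\!\!\int_0^t\Big(\frac s2-\frac{s^2}{6t}\Big)\,ds\,dt=\frac1{18}+\frac7{108}=\frac{13}{108}.\]
Changing one $c_i$ changes the sum by $O(b^2)$, so its variance is $O(b^5)$. Similarly, $\ell(u)=\sum c_i$ has mean asymptotic to $b^2/4$ and variance $O(b^3)$. So with high probability, the average hook length is $(\frac{13}{27}+o(1))b$.

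Now let $w\in S_n$ be uniform, and split $[n]$ into four nearly equal intervals $I_1,\ldots,I_4$. Let $u_i$ be the pattern formed by the points $(p,w(p))\in I_i\times I_i$. Conditioned on its size, $u_i$ is uniform. With high probability that size is $(1+o(1))b$, where $b=n/16$. Apply Lemma~\ref{lemma:lower} to $u_1\times\cdots\times u_4$. With high probability $\ell=(1+o(1))b^2$, and $\Pi\leq((\frac{13}{27}+o(1))b)^\ell$ by the AM-GM inequality. Hence
\[\log\EG(w)\geq\ell\left(\tfrac12\log\ell-\tfrac12-\log\tfrac{13b}{27}+o(1)\right)=\left(\log\tfrac{27}{13}-\tfrac12+o(1)\right)b^2.\]
By (I), this gives the first bound.

For the second, take $n=3b$, and let $w$ be the block sum of three copies of the longest element of $S_b$. Each block gives a staircase, which has $b-i$ hooks of length $2i-1$ for $1\leq i<b$. So $\ell\sim3b^2/2=n^2/6$ and $\log\Pi=\ell(\log(2b)-\frac32+o(1))$. Lemma~\ref{lemma:lower} gives $\log\EG(w)\geq\ell(1+\frac12\log\frac38+o(1))$.
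\end{proof}

\begin{proposition}\label{prop:upper}
$\kappa\leq\frac18\log2$ and $\kappa^*\leq\frac14\log2$.
\end{proposition}
\begin{proof}
Let $w_0$ be the longest element of $S_n$, and let $\delta=(n-1,\ldots,1)$. Then $F_{w_0}=s_\delta$ \cite{Stanley84}. The function $F_w$ generates the length-additive factorizations of $w$ into decreasing words \cite{FS}. So, in two sets of variables,
\[F_{w_0}(x,y)=\sum_{w\in S_n}F_w(x)F_{w^{-1}w_0}(y).\]
Therefore $a_{w,\lambda}\,a_{w^{-1}w_0,\nu}$ is at most the Littlewood-Richardson coefficient $c^\delta_{\lambda,\nu}$. Counting dimensions in a restricted and in an induced representation gives
\[c^\delta_{\lambda,\nu}f^\lambda f^\nu\leq f^\delta\text{ \ \ and \ \ }c^\delta_{\lambda,\nu}f^\delta\leq\binom{|\delta|}{|\lambda|}f^\lambda f^\nu.\]
Multiplying these, $(c^\delta_{\lambda,\nu})^2\leq2^{|\delta|}$ (cf.~I.~Pak-G.~Panova-D.~Yeliussizov \cite{PPY}). At most $4^n$ partitions fit inside $\delta$, so
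\[\EG(w)\,\EG(w^{-1}w_0)\leq16^n\,2^{n^2/4}.\]
This bounds $\kappa^*$. If $w$ is uniform then so is $w^{-1}w_0$, and (I) gives $2\kappa\leq\frac14\log2$.
\end{proof}

Propositions~\ref{prop:lower} and~\ref{prop:upper} prove (III). They do not separate the two constants, so we do that directly. This completes the proof of Theorem~\ref{thm:main}.

\begin{proposition}
$\kappa<\kappa^*$.
\end{proposition}
\begin{proof}
Fix a small $\eta>0$, and let $w=w_n\in S_n$ converge to $\Leb$. Put $t=\lfloor\eta n\rfloor$, and call a value \emph{large} if it exceeds $n-t$. The last $t$ positions of $w$ contain $m=(\eta^2+o(1))n$ large values.

First move these $m$ values to the last $m$ positions, keeping their order. This takes at most $mt$ swaps of adjacent entries, each of which removes an inversion. Next, whenever a value $c$ in the last $m$ positions has $c+1$ to its left, exchange these two values. Each exchange removes an inversion between one of the last $m$ entries and another large entry, so there are at most $mt$ exchanges. At the end we have a permutation $v\leq w$ that fixes $n-m+1,\ldots,n$. For large $n$,
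\[\ell(w)-\ell(v)\leq2mt\leq3\eta^3n^2.\]

By Theorem~\ref{thm:KM}, every reduced pipe dream for $w$ contains one for $v$. So Proposition~\ref{prop:removal} gives
\[\EG(w)\leq4^n(3/\eta^3)^{3\eta^3n^2}\max_{u\in S_{n-m}}\EG(u).\]
Letting $n\to\infty$,
\[\kappa\leq(1-\eta^2)^2\kappa^*+3\eta^3\log(3/\eta^3).\]
Since $\kappa^*>0$, the right side is less than $\kappa^*$ when $\eta$ is small.
\end{proof}

\subsection{Remarks}\label{sec:remarks}
For $\eps<\kappa$, the failure probability in Theorem~\ref{thm:main}(I) is at least $e^{-O(n)}$. To see this, split $[n]$ into $m$ nearly equal intervals. A uniform $w$ preserves each of them with probability at least $m^{-n}$. In that case $\mu_w$ is within $O(1/m)$ of the limit of the identity permutations, where ${\mathcal E}$ vanishes. By Theorem~\ref{thm:permuton}, $\EG(w)<e^{(\kappa-\eps)n^2}$ for all such $w$, once $m$ is a large enough constant and $n$ is large.

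The proof of (I) applies equally to $\Upsilon$ and $\#\Red$. For uniform $w$, the variance of $\ell(w)$ is $O(n^3)$. So, with high probability,
\[\Upsilon(w)=e^{({\mathcal U}(\Leb)+o(1))n^2}\text{ \ \ and \ \ }\#\Red(w)=n^{n^2/4}\,e^{({\mathcal R}(\Leb)+o(1))n^2}.\]

The dilation argument shows that these limits exist, but it does not evaluate them.

\begin{problem}
Determine $\kappa$, $\kappa^*$ and $\max_\mu{\mathcal U}(\mu)$. Which permutons maximize ${\mathcal E}$?
\end{problem}

\end{document}
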